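# Slicing and small-ball estimates by a first variation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the optimal small-ball estimate for isotropic log-concave vectors, and of Bourgain's slicing theorem. We maximize $\frac2n\log f(0)+6\sqrt s$ over pairs $(f,s)$ in which $f$ is an even, isotropic, $s$-strongly log-concave density. One first-order perturbation shows that the maximizer is the standard Gaussian. The proof uses no optimal transport, stochastic calculus, thin-shell estimate, $M$-ellipsoid or reverse Santaló inequality.

## 1. Introduction

A random vector in $\mathbb R^n$, or its density, is *isotropic* if it has mean zero and identity covariance.

**Theorem.** *Let $X$ be an isotropic random vector in $\mathbb R^n$ with log-concave density $f$. Then*
$$\sup f^{1/n}\le e^3/\sqrt\pi, \tag{1}$$
*and for all $y\in\mathbb R^n$ and $\varepsilon>0$,*
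$$\mathbb P\big(|X-y|^2\le\varepsilon n\big)\le(2e^7\varepsilon)^{n/2}. \tag{2}$$
*In particular, with $c_0=(2e^7)^{-2}$, this probability is at most $\varepsilon^{c_0n}$ whenever $0<\varepsilon<c_0$.*

The last assertion is the main theorem of Bizeul [1]. Inequality (1) is the slicing theorem: applied to uniform measures, it gives $L_K<12$ for the isotropic constant of every convex body $K$.

### Previous proofs

Klartag and Lehec [12] proved the slicing theorem using stochastic localization, Guan's bound [9] and $M$-ellipsoids. Bizeul [1] proved the small-ball estimate from Guan's bound and deduced slicing, following Dafnis and Paouris [8]. Several further proofs appeared in 2026.

* Brazitikos [4] gave a deterministic proof. He applies Klartag's improved Lichnerowicz inequality [11] to dyadic spectral blocks of the covariance of $e^{-t|x|^2/2}f$, and obtains a small-ball estimate at one radius by Gaussian concentration. He then reaches slicing through $L_p$-centroid bodies and the reverse Santaló inequality.
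* Brazitikos and E. Milman [5], and Klartag and Lehec [13], gave short deductions from sharp thin-shell estimates. Those estimates rest on the moment-measure argument of Chen and Klartag [6].
* OpenAI [14] announced the sharp bound, attained by simplices, with a much more involved argument.
* Kipp and E. Milman [10] gave what is, to my knowledge, the simplest proof so far. It yields $\sqrt2$ in (1). It uses the Brenier map from the Gaussian, Caffarelli's regularity and contraction theorems, and a linear position adapted to that map. The Monge–Ampère equation is differentiated twice and tested in two ways, to control the Hessian of the transport potential and its matrix logarithm.

### What is new

The contribution is the proof. The Theorem is known, and the constants here are worse than those of [10, 13, 14].

The new step is the perturbation in Section 2. It increases the strong log-concavity parameter $s$ *while keeping the measure isotropic*. Raising $s$ by $ds$ lowers $\frac2n\log f(0)$ by less than $3\,ds/\sqrt s$, which is integrable, and at $s=1$ the measure must be Gaussian.

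Since the covariance is always the identity, there is no covariance spectrum to control, as there is in [1, 4, 9, 12]. Since we track $f(0)$ itself, no geometric reduction from small balls to slicing is needed. In comparison with [10], the Monge–Ampère equation and its regularity theory are replaced by one linear equation for a symmetric matrix, together with Bochner's formula.

Beyond calculus and elementary convexity, we quote only two classical facts.

* **Prékopa's theorem** [15]: a convolution of log-concave functions is log-concave.
* **Weyl's lemma:** a distributional solution of a homogeneous linear elliptic equation with smooth coefficients is smooth.

### Borrowed ideas

Lemma 1 combines Klartag's proof of the improved Lichnerowicz inequality [11] with the gain for even functions found by Cordero-Erausquin, Fradelizi and Maurey [7]. Brazitikos [4] already paired deterministic Gaussian tilts with Klartag's inequality to obtain an integrable singularity. Requiring both the Gaussian factor and the covariance to be scalar recalls Bobkov's maximal Gaussian measure position [2]. Extremizers of the isotropic constant were used in [3] and [1].

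## 2. The proof

Fix $n$, and let $\gamma$ be the standard Gaussian density on $\mathbb R^n$. Let $\mathcal P$ be the set of pairs $(f,s)$ such that $s\ge0$, $f$ is an even isotropic probability density, and
$$x\mapsto f(x)\,e^{s|x|^2/2}\quad\text{is log-concave.}$$
Such an $f$ is log-concave. It is positive and continuous near $0$, where it attains its maximum. Define
$$J(f,s)=\frac2n\log f(0)+6\sqrt s .$$
We give the symmetric $n\times n$ matrices the inner product $\langle M,N\rangle=\operatorname{tr}(MN)$ and its norm $|M|$. The identity matrix $I$ has $|I|^2=n$.

We use three lemmas, all proved in Section 3.

**Lemma 1.** *If $(f,s)\in\mathcal P$, $s>0$, and $X$ has density $f$, then for every symmetric matrix $M$,*
$$\operatorname{Var}(MX\cdot X)\le\frac{4|M|^2}{s+\sqrt s}.$$

**Lemma 2.** *The only pair $(f,s)\in\mathcal P$ with $s\ge1$ is $(\gamma,1)$.*

**Lemma 3.** *$J$ attains its maximum on $\mathcal P$.*

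**Proposition.** *The maximum of $J$ is attained at $(\gamma,1)$. Consequently, every even isotropic log-concave density $g$ satisfies $g(0)^{1/n}\le e^3/\sqrt{2\pi}$.*

*Proof.* By Lemmas 2 and 3, it suffices to show that a pair $(f,s)\in\mathcal P$ with $s<1$ is not a maximizer. The second assertion is then the inequality $J(g,0)\le J(\gamma,1)$.

**The direction.** Let $X$ have density $f$. Define a linear operator $T$ on symmetric matrices by
$$\langle TM,N\rangle=\tfrac12\operatorname{Cov}(MX\cdot X,\;NX\cdot X).$$
It is self-adjoint and positive semidefinite. If $s>0$, Lemma 1 shows that its eigenvalues are at most
$$\tau_*=\frac2{s+\sqrt s},\qquad\text{and}\qquad s\tau_*=\frac{2\sqrt s}{1+\sqrt s}<1 .$$
Hence there is a symmetric matrix $M$ with
$$M-s\,TM=I. \tag{3}$$
If $s=0$, then (3) holds with $M=I$.

**The perturbation.** For small $t\ge0$, consider the even probability density
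$$p_t(x)=Z_t^{-1}f(x)\,e^{-t\,Mx\cdot x/2},$$
and let $A_t$ be its covariance matrix. Expanding the exponential gives
$$Z_t=1-\tfrac t2\operatorname{tr}M+O(t^2),\qquad A_t=I-t\,TM+O(t^2). \tag{4}$$
For $s>0$ the expansion is justified by $f(x)\le f(0)e^{-s|x|^2/2}$. For $s=0$ it is justified because $M=I$, $t\ge0$, and $f$ has all moments.

Return to isotropic position by setting
$$f_t(x)=(\det A_t)^{1/2}\,p_t(A_t^{1/2}x).$$
Since $f$ is a log-concave function times $e^{-s|x|^2/2}$, the density $f_t$ is a log-concave function times $e^{-B_tx\cdot x/2}$, where
$$B_t=A_t^{1/2}(sI+tM)A_t^{1/2}=sI+t(M-s\,TM)+O(t^2).$$
By (3), $B_t=(s+t)I+O(t^2)$. Let $s_t$ be the least eigenvalue of $B_t$. Then for small $t\ge 0$,
$$(f_t,s_t)\in\mathcal P,\qquad s_t=s+t+O(t^2). \tag{5}$$
Also $f_t(0)=f(0)(\det A_t)^{1/2}/Z_t$, so (4) gives
$$\frac2n\log f_t(0)=\frac2n\log f(0)-\kappa t+O(t^2),\qquad \kappa=\frac1n\operatorname{tr}(TM-M). \tag{6}$$

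**The gain exceeds the loss.** If $s=0$, then (5) and (6) give $J(f_t,s_t)-J(f,0)=6\sqrt t+O(t)$. This is positive for small $t>0$.

If $0<s<1$, then by (3),
$$\kappa=\frac1n\big\langle (T-\mathrm{Id})(\mathrm{Id}-sT)^{-1}I,\;I\big\rangle .$$
The function $\tau\mapsto(\tau-1)/(1-s\tau)$ is increasing on $[0,\tau_*]$, since its derivative is $(1-s)/(1-s\tau)^2$. Diagonalizing $T$ and using $|I|^2=n$, we get
$$\kappa\le\frac{\tau_*-1}{1-s\tau_*}=\frac{2+\sqrt s}{\sqrt s}<\frac3{\sqrt s}.$$
Therefore
$$J(f_t,s_t)-J(f,s)=\Big(\frac3{\sqrt s}-\kappa\Big)t+O(t^2)>0$$
for small $t>0$. In both cases $(f,s)$ is not a maximizer. ∎

*Proof of the Theorem.* We use the standard symmetrization. Let $X'$ be an independent copy of $X$. The density $g$ of $(X-X')/\sqrt2$ is even, isotropic and log-concave, and $g(0)=2^{n/2}\int f^2$. For every $x$, log-concavity gives
$$f(x)=\int f(x)f(z)\,dz\le\int f\Big(\frac{x+z}2\Big)^2dz=2^n\int f^2=2^{n/2}g(0).$$
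Thus (1) follows from the Proposition.

The centered ball of radius $\sqrt n$ has volume at most $(2\pi e)^{n/2}$, because $\gamma\ge(2\pi e)^{-n/2}$ on it. Hence
$$\mathbb P\big(|X-y|^2\le\varepsilon n\big)\le(e^6/\pi)^{n/2}(2\pi e\,\varepsilon)^{n/2}=(2e^7\varepsilon)^{n/2}.$$
If $\varepsilon<c_0$, then $2e^7\varepsilon\le\sqrt\varepsilon$, so the right side is at most $\varepsilon^{n/4}\le\varepsilon^{c_0n}$. ∎

## 3. Proofs of the lemmas

### Proof of Lemma 1

We may assume that $f$ is smooth and positive. Indeed, let $G$ be an independent standard Gaussian vector, and replace $X$ by $\sqrt{1-\delta}\,X+\sqrt\delta\,G$. By completing the square and applying Prékopa's theorem, its density forms a pair in $\mathcal P$ with the parameter $((1-\delta)/s+\delta)^{-1}$. As $\delta\to0$, this parameter tends to $s$, and the moments converge to those of $X$.

So let $d\mu=f\,dx=e^{-V}dx$, with $V$ smooth and $\nabla^2V\ge sI$. Write $\|\cdot\|$ for the $L^2(\mu)$ norm and $Lu=\Delta u-\nabla V\cdot\nabla u$. For $u\in C_c^\infty$ and smooth $g$, integration by parts gives
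$$\int g\,Lu\,d\mu=-\int\nabla g\cdot\nabla u\,d\mu. \tag{7}$$
We use a standard duality, as in [7].

> **(D)** Let $a>0$. If $\|Lu\|^2\ge a\|\nabla u\|^2$ for all $u\in C_c^\infty$, then $a\operatorname{Var}_\mu g\le\|\nabla g\|^2$ for all smooth $g\in L^2(\mu)$. The same implication holds with both $u$ and $g$ restricted to even functions.

To prove (D), we first check that $L(C_c^\infty)$ is dense among the mean-zero functions in $L^2(\mu)$. If $\varphi\in L^2(\mu)$ is orthogonal to $L(C_c^\infty)$, then $\varphi$ is smooth and $L\varphi=0$, by Weyl's lemma. Integration by parts then gives $\|\nabla(\chi\varphi)\|=\|\varphi\nabla\chi\|$ for all $\chi\in C_c^\infty$. Taking cutoffs equal to $1$ on larger and larger balls, with $\sup|\nabla\chi|\to0$, shows that $\varphi$ is constant. This proves density.

Now (7) and the hypothesis give $|\int g\,Lu\,d\mu|\le a^{-1/2}\|\nabla g\|\,\|Lu\|$. Letting $Lu\to g-\int g\,d\mu$ proves (D). If $g$ is even, we may replace each $u$ by its even part, because $V$ is even.

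Let $\lambda\in[0,1]$ be the largest constant such that $\lambda\operatorname{Var}_\mu g\le\|\nabla g\|^2$ for all smooth $g\in L^2(\mu)$. For $u\in C_c^\infty$, put $m=\int\nabla u\,d\mu$. Bochner's formula, which is the equality below, follows from (7) and $\nabla Lu=L\nabla u-\nabla^2V\,\nabla u$. Applying the definition of $\lambda$ to each $\partial_iu$, we obtain
$$\|Lu\|^2=\int\big(|\nabla^2u|^2+\nabla^2V\,\nabla u\cdot\nabla u\big)\,d\mu\ \ge\ (\lambda+s)\|\nabla u\|^2-\lambda|m|^2. \tag{8}$$

By (7), $m_i=-\int x_i\,Lu\,d\mu$. The coordinates $x_i$ are orthonormal in $L^2(\mu)$, so $|m|^2\le\|Lu\|^2$. Thus (8) and (D) give
$$\lambda\ge\frac{\lambda+s}{1+\lambda},\qquad\text{that is,}\qquad\lambda\ge\sqrt s .$$
This is Klartag's inequality.

If $u$ is even, then $m=0$. So (8) and the even case of (D) give
$$(s+\sqrt s)\operatorname{Var}_\mu g\le\|\nabla g\|^2$$
for smooth even $g\in L^2(\mu)$. Take $g(x)=Mx\cdot x$, for which $\|\nabla g\|^2=4|M|^2$ by isotropy. ∎

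### Proof of Lemma 2

Since $s\ge1$, the function $h=f/\gamma$ is even and log-concave. It is therefore bounded and non-increasing along rays from $0$. Put $\bar h(x)=h(\sqrt n\,x/|x|)$. Then
$$\int(|x|^2-n)\,(h-\bar h)\,\gamma\,dx=0,$$
because the term with $h$ vanishes by isotropy, and the term with $\bar h$ vanishes in polar coordinates.

The integrand is nowhere positive, so $h=\bar h$ almost everywhere. As $h$ is continuous at $0$, it equals $h(0)$ almost everywhere, and hence everywhere by log-concavity. So $f=\gamma$. Finally, $\gamma\, e^{s|x|^2/2}$ is log-concave only if $s\le1$. ∎

### Proof of Lemma 3

This is the usual compactness of isotropic log-concave densities in a fixed dimension. In this proof, $c$, $C$ and the constants implied by $\asymp$ are positive and depend only on $n$. They do not enter the Theorem.

*Uniform bounds.* Let $(f,s)\in\mathcal P$ and $K=\{f\ge f(0)/e\}$. This is a bounded symmetric convex neighbourhood of $0$. Let $\|\cdot\|_K$ be its gauge. Log-concavity gives
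$$e^{-1}\mathbf 1_K(x)\le f(x)/f(0)\le e^{1-\|x\|_K}.$$
Integrating against $1$ and against $(x\cdot\theta)^2$, for a unit vector $\theta$, we find
$$f(0)\operatorname{vol}(K)\asymp1,\qquad f(0)\int_K(x\cdot\theta)^2dx\asymp1.$$
The average of $(x\cdot\theta)^2$ over $K$ is comparable to its supremum, since $K\supset\frac34z+\frac14K$ for every $z\in K$. Hence $\sup_{x\in K}x\cdot\theta\asymp1$ for all $\theta$, and so $f(0)\asymp1$. It follows that
$$c\,\mathbf 1_{\{|x|\le c\}}\le f(x)\le Ce^{-c|x|}. \tag{9}$$

*Passing to a limit.* Take a maximizing sequence $(f_k,s_k)$. By Lemma 2, $s_k\le1$. Pass to a subsequence along which $s_k\to s$ and $f_k$ converges at every rational point. Put $f=\liminf f_k$. Then $f$ is even, and $fe^{s|x|^2/2}$ is log-concave, being a lower limit of log-concave functions.

Let $D$ be the convex set $\{f>0\}$. Near an interior point of $D$, the concave functions $\log f_k$ are eventually uniformly bounded, hence locally equi-Lipschitz. So $f_k\to f$ in the interior of $D$, which contains $0$ by (9).

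Outside $\overline D$ we have $f_k\to0$. Indeed, suppose $\limsup f_k(x)>0$. By (9) and log-concavity, $D$ contains every rational interior point of the convex hull of $x$ and the ball $\{|z|\le c\}$. Hence $x\in\overline D$.

Thus $f_k\to f$ almost everywhere and at $0$. By (9) and dominated convergence, $f$ is an isotropic probability density. So $(f,s)\in\mathcal P$ and $J(f,s)=\lim J(f_k,s_k)$. ∎
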